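\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cI}{\mathcal I}
\newcommand{\cA}{\mathcal A}
\newcommand{\bA}{\mathbf A}
\newcommand{\bb}{\mathbf b}
\newcommand{\sD}{\mathsf D}
\newcommand{\ep}{\varepsilon}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\pv}{\operatorname{p.v.}}

\title{Asymptotics of Hankel determinants and their $\beta$-analogues with an arbitrary real-analytic potential and Fisher-Hartwig singularities}
\author{Claude}
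\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the large $n$ behaviour, down to the multiplicative constant, of Hankel determinants with Fisher-Hartwig singularities and an arbitrary real-analytic potential, and of their analogues for every Dyson index $\beta>0$. No regularity is required of the equilibrium measure. Its density may vanish to any order in the bulk or at an edge, its support may have several components, the variational inequality need not be strict, and the singularities of the weight may sit on the zeros of the density. Each edge, zero and singularity contributes an explicit power of $n$ and a constant that depends only on $\beta$ and on its local type. All other factors are explicit.
\end{abstract}

\section{Introduction}

Partition functions of unitary invariant random matrices, moments of their characteristic polynomials and exponential moments of their counting functions are all Hankel determinants with Fisher-Hartwig (FH) singularities. The asymptotics of these determinants are well understood when the potential is regular. Regularity fails at the phase transitions of the model, and the purpose of this paper is to dispense with it.

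Let $\beta>0$ and let $\cI\subset\R$ be a closed interval. We study
\begin{equation}\label{Dn}
D_n=\frac1{n!}\int_{\cI^n}\Pi(x)^\beta\prod_{i=1}^ne^{-\frac{\beta n}2V(x_i)}e^{W(x_i)}\omega(x_i)\,dx_i,\qquad \Pi(x)=\prod_{i<k}|x_i-x_k|.
\end{equation}
For $\beta=2$ this is the Hankel determinant $\det\big(\int_\cI x^{i+k}e^{-nV+W}\omega\,dx\big)_{i,k=0}^{n-1}$. The potential $V$ is real-analytic on $\cI$, and $V(x)/\log|x|\to+\infty$ at each infinite end of $\cI$. The function $W$ is real and smooth, with $|W|\le C(1+|V|)$. The factor $\omega$ is described below.

Write $U^\nu(z)=\int\log|z-s|\,d\nu(s)$. The equilibrium measure $\mu$ minimizes $\int(V-U^\nu)\,d\nu$ over probability measures $\nu$ on $\cI$, and we call the minimum $I_V$. For a suitable constant, the function
\begin{equation}\label{EL}
\zeta=\tfrac12V-U^\mu-\mathrm{const}
\end{equation}
is nonnegative on $\cI$ and vanishes on $\supp\mu$. By \cite{DKM}, $\supp\mu$ is a finite union of intervals, called cuts. On a cut $[A,B]$ the density $\rho$ of $\mu$ is an analytic function divided by $\sqrt{(x-A)(B-x)}$. Thus $\rho(x)\sim c\,|x-t|^\kappa$ near each $t\in\supp\mu$, and there are three kinds of points:
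\begin{enumerate}
\item \emph{interior points} of a cut, with $\kappa\in\{0,2,4,\dots\}$;
\item \emph{hard edges}, which are endpoints of $\cI$, with $\kappa\in\{-\frac12,\frac12,\frac32,\dots\}$;
\item \emph{soft edges}, with $\kappa\in\{\frac12,\frac52,\dots\}$. Beyond a soft edge, $\zeta(x)=\frac{\pi c}{\kappa+1}|x-t|^{\kappa+1}(1+O(|x-t|))$.
\end{enumerate}
The function $\zeta$ may also vanish at finitely many \emph{exterior points} $y_l\notin\supp\mu$, where $\zeta(x)\sim\zeta_l|x-y_l|^{o_l}$. The potential is \emph{regular} if $\kappa$ always takes the first value in its list and there are no exterior points. We do not assume this.

Fix \emph{marked points} $t_1<\dots<t_p$ in $\supp\mu$, among them all edges and all zeros of $\rho$. Let $\rho(x)\sim c_j|x-t_j|^{\kappa_j}$ at $t_j$, and set
\[
\omega(x)=\prod_{j=1}^p|x-t_j|^{\alpha_j}e^{\gamma_j\one_{x<t_j}},\qquad\alpha_j>-1,\quad\gamma_j\in\R,
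\]
with $\gamma_j=0$ at edges. The \emph{type} $\tau_j$ of $t_j$ consists of its kind and the numbers $\kappa_j,\alpha_j,\gamma_j$. We put
\begin{equation}\label{weights}
a_j=\alpha_j+\Big(\frac\beta2-1\Big)\kappa_j,\qquad
\Delta_j=\frac1{2\beta}\Big(a_j^2+\frac{\gamma_j^2}{\pi^2}\Big)-\frac1{16}\one_{t_j\text{ is an edge}}.
\end{equation}

We recall what is known, starting with $\beta=2$ and regular potentials. For one cut and $\omega=1$, see \cite{EM,Jo}. FH singularities were handled for classical weights in \cite{Kr,IK,DIK}, for general potentials with two soft edges in \cite{BWW,Ch}, and for Laguerre-type and Jacobi-type potentials by Charlier and Gharakhloo \cite{CG}, whose paper is our starting point. Several cuts were treated in \cite{CFWW}. Without regularity, only particular situations have been analysed. Bleher and Its \cite{BI} studied the quartic potential near its interior critical point, and Dai, Du and Lu \cite{DDL} recently considered singular edge points. For exterior points see \cite{Ey,Cl}.

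For general $\beta$ there is no Riemann-Hilbert problem to work with. Expansions of $D_n$ for regular potentials and $\omega=1$ are due to Borot and Guionnet \cite{BG1,BG2} and Shcherbina \cite{Sh}. FH asymptotics were conjectured in \cite{FF}, and were proved for real root singularities on the circle in \cite{CMNN}. When the density is allowed to vanish, $\log D_n$ is known up to $o(n)$ \cite{LS,BLS}. We are not aware of any result beyond that order for a non-regular potential and general $\beta$.

We first state the one-cut case, where the formula can be compared term by term with \cite{CG}. If $f=\sum f_kT_k$ and $g=\sum g_kT_k$ are Chebyshev expansions on $[-1,1]$, let
\[
B(f,g)=\frac14\sum_{k\ge1}kf_kg_k.\qquad\text{Also let}\qquad\Xi_\beta=\frac\beta2\log(\pi\beta)+1-\frac\beta2-\log\Gamma\Big(1+\frac\beta2\Big).
\]

\begin{theorem}[one cut]\label{thm1}
There are constants $\mathsf C_\beta(\tau)\in(0,\infty)$, depending only on $\beta$ and on the type $\tau$, with the following property. Suppose that $\supp\mu=[-1,1]$ and that there are no exterior points. Write $\rho=\rho_0\prod_j|x-t_j|^{\kappa_j}$, so that $\rho_0$ is analytic and positive on $[-1,1]$, and put $W_\beta=W+(\frac\beta2-1)\log\rho_0$. Then, for some $c>0$, as $n\to\infty$,
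\begin{equation}\label{main}
D_n=\exp\Big(C_1n^2+\big(\tfrac\beta2-1\big)n\log n+C_2n+C_3\log n+C_4+O(n^{-c})\Big),
\end{equation}
where
\begin{align*}
C_1&=-\frac\beta2I_V,\qquad
C_2=\Xi_\beta+\int\Big(W+\log\omega+\big(\tfrac\beta2-1\big)\log\rho\Big)d\mu,\qquad
C_3=\sum_{j=1}^p\frac{\Delta_j}{\kappa_j+1},\\
C_4&=\sum_{j=1}^p\Big(\log\mathsf C_\beta(\tau_j)+\frac{\Delta_j\log c_j}{\kappa_j+1}\Big)+\frac1\beta B(W_\beta,W_\beta)
+\frac1\beta\sum_{j=1}^pa_j\Big(\frac1\pi\int_{-1}^1\frac{W_\beta(x)\,dx}{\sqrt{1-x^2}}-W_\beta(t_j)\Big)\\
&\quad+\frac1{\beta\pi^2}\sum_{j=2}^{p-1}\gamma_j\Big(\sqrt{1-t_j^2}\,\pv\!\int_{-1}^1\frac{W_\beta(x)\,dx}{(t_j-x)\sqrt{1-x^2}}+\frac{\gamma_j}2\log(1-t_j^2)+\pi\arcsin t_j\sum_{k=1}^pa_k\Big)\\
&\quad+\frac1\beta\sum_{j<k}\Big(\frac{\gamma_j\gamma_k}{\pi^2}\log\frac{1-t_jt_k+\sqrt{(1-t_j^2)(1-t_k^2)}}{|t_j-t_k|}-a_ja_k\log(2|t_j-t_k|)+\frac{a_k\gamma_j-a_j\gamma_k}2\Big).
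\end{align*}
\end{theorem}

For the general case, let $\Omega=(\Omega_i)$ be the vector of $\mu$-masses of the cuts. For an exterior point $y_l$ define
\begin{equation}\label{el}
e_l(N)=\Big(1-\frac\beta2\Big)N-\frac1{o_l}\Big(N+\frac\beta2N(N-1)\Big),\qquad N\in\N=\{0,1,2,\dots\}.
\end{equation}

\begin{theorem}[every real-analytic potential]\label{thm2}
With no assumption on $\mu$, as $n\to\infty$,
\[
D_n=\exp\Big(C_1n^2+\big(\tfrac\beta2-1\big)n\log n+C_2n+C_3\log n+C_4\Big)\big(\Theta(n\Omega)+o(1)\big).
\]
Here $C_1$ and $C_2$ are as in Theorem \ref{thm1},
\[
C_3=\sum_{j=1}^p\frac{\Delta_j}{\kappa_j+1}+\sum_l\max_{N\in\N}e_l(N),
\]
and $C_4$ is the sum of the one-cut constants $C_4^{(i)}$ of the cuts, defined in Section \ref{sec8}. The function $\Theta$ is the finite sum of theta series given in \eqref{Theta}. It is positive, continuous and periodic.
\end{theorem}

\begin{remark}
The spacing of the particles near $t_j$ is $\ell_j=(nc_j)^{-1/(\kappa_j+1)}$, and $t_j$ contributes the factor $\mathsf C_\beta(\tau_j)\ell_j^{-\Delta_j}$. This agrees with the heuristic description of matrix models by a free boson with a twist field of dimension $\frac1{16}$ at each edge \cite{Ko}. For $\beta\neq2$, a zero of $\rho$ acts like a root-type singularity of exponent $(\frac\beta2-1)\kappa_j$.
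\end{remark}

\begin{remark}
We obtain the constants $\mathsf C_\beta(\tau)$ as limits and do not evaluate them in general. Since they depend only on the type, one solvable example determines each of them. For instance, comparison with \cite[Theorem 1.3]{CG} gives, at an interior point with $\kappa=0$,
\[
\mathsf C_2(\tau)=\pi^{\alpha^2/4}(4\pi)^{-b^2}\,\frac{G(1+\frac\alpha2+b)\,G(1+\frac\alpha2-b)}{G(1+\alpha)},\qquad b=\frac\gamma{2\pi i},
\]
where $G$ is Barnes' function. Our weights are positive, whereas \cite{CG} also allows complex exponents.
\end{remark}

\section{Applications}

The $\beta$-ensemble is the probability measure proportional to the integrand of \eqref{Dn} with $W=0$ and $\omega=1$. In the first three paragraphs, $V$ is as in Theorem \ref{thm1}.

\paragraph{Partition functions at critical points.} For $\omega=1$, a point with exponent $\kappa$ contributes
\[
\frac1{\kappa+1}\Big(\frac{(\beta-2)^2\kappa^2}{8\beta}-\frac{\one_{\rm edge}}{16}\Big)
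\]
to the coefficient of $\log n$. For $\beta=2$, a soft edge with $\kappa=2k+\frac12$ gives $-\frac1{8(4k+3)}$ and an interior zero gives nothing. The critical quartic potential has two regular soft edges and one double zero, so that $C_3=-\frac1{12}+\frac{5(\beta-2)^2}{24\beta}$.

\paragraph{Central limit theorems.} Replacing $W$ by $sW$ in \eqref{main} shows that $\sum_iW(x_i)-n\int W\,d\mu$ converges to a normal law with mean $(1-\frac2\beta)B(W,\log\rho)$ and variance $\frac2\beta B(W,W)$. In \cite{BLS} this was proved under linear constraints on $W$ at the zeros of $\rho$, and it was asked whether they are needed. In the one-cut case they are not.

\paragraph{Moments of the characteristic polynomial.} If $t\in[-1,1]$ has exponent $\kappa$ and $\alpha>-1$, then $\E\prod_i|t-x_i|^\alpha$ is asymptotic to a positive constant times
\[
e^{n\alpha U^\mu(t)}\,n^{\frac{\alpha(\alpha+(\beta-2)\kappa)}{2\beta(\kappa+1)}}.
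\]

\paragraph{Outliers.} The proof of Theorem \ref{thm2} shows that, with probability tending to one, the number of particles near $y_l$ maximizes $e_l$. At a quadratic exterior point this number is $0$ for $\beta>1$, and it is $\lfloor1/\beta\rfloor$ whenever $1/\beta\notin\N$.

\subsection*{Outline}
As in \cite{Kr,CG}, we integrate differential identities from an explicit starting point:
\[
\text{Selberg}\ \mapsto\ \text{slowly varying Jacobi-type weights}\ \mapsto\ \text{one singular cut}\ \mapsto\ \text{general }V.
\]
The starting point is computed in Section \ref{sec5}, and the three arrows are Sections \ref{sec6}, \ref{sec7} and \ref{sec8}. The second arrow modifies the weight only near the marked points, on a scale slightly larger than the spacing. Section \ref{sec4} shows that the cost of such a modification does not depend on the rest of the system. It plays the part of the local parametrices of the Riemann-Hilbert method. Section \ref{sec3} contains the a priori estimates.

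Several ideas are borrowed. The rigidity estimate adapts the classical link between Lagrange interpolation and discrepancy \cite{ET}, which was used for planar Coulomb gases in \cite{AR}. Loop equations and changes of variables are used as in \cite{Jo,BFG,BLS}, and conditioning on a window as in \cite{BEY}. Lemma \ref{zero} is a variant of the Mermin-Wagner argument. A local surgery on FH singularities appears, for the unitary group, in \cite{BF}. Section \ref{sec8} follows the Gaussian linearization of \cite{Sh} and the summation over outliers of \cite{Ey}.

\paragraph{Notations.} The constants $C,c>0$ do not depend on $n$ and may change from line to line. We write $X\prec Y$, or $X=O_\prec(Y)$, if $|X|\le(\log n)^CY$ for large $n$. An event is \emph{overwhelming} if its complement has probability at most $e^{-(\log n)^2}$. For random $X$, the bound $X\prec Y$ is meant on an overwhelming event. Whenever we take the expectation of such a bound, $|X|\le n^C$ always holds, so the complement is negligible. $\TV$ denotes total variation, and a dot denotes $\partial_s$.

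\section{Rigidity and differential identities}\label{sec3}

\subsection{Gases}
A \emph{gas} is a pair $(m,w)$, where $m$ is a compactly supported positive measure on $\R$ with integer mass $N$, and $w\ge0$ is integrable. Its partition function is
\begin{equation}\label{Z}
Z(m,w)=\frac{e^{\frac\beta2\int U^mdm}}{N!}\int_{\R^N}\Pi(x)^\beta\prod_{i=1}^Ne^{-\beta U^m(x_i)}w(x_i)\,dx_i.
\end{equation}
We write $\E$ for the expectation under the corresponding probability measure, and
\[
\xi=\sum_i\delta_{x_i},\qquad\eta=\xi-m,\qquad h(x)=\eta((-\infty,x]).
\]
By \eqref{EL},
\begin{equation}\label{DZ}
D_n=e^{C_1n^2}Z\big(n\mu,\,e^{-\beta n\zeta+W}\omega\one_\cI\big).
\end{equation}
Along a path of gases of constant mass,
\begin{equation}\label{diff}
\partial_s\log Z(m_s,w_s)=-\beta\,\E\int U^{\dot m}d\eta+\E\int\frac{\dot w}{w_s}\,d\xi.
\end{equation}
A family of gases depending on $n$ is \emph{admissible} if the following hold.
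\begin{itemize}
\item[(A1)] $N\le n^C$, $m(I)\le n^C|I|^{1/2}$ for every interval $I$, and $\supp m$ is a finite union of intervals of length at least $n^{-C}$.
\item[(A2)] For each $A$ there is $C$ such that $\int_Iw\ge e^{-(\log n)^C}$ for all intervals $I\subset\supp m$ of length $n^{-A}$.
\item[(A3)] $m$ and $w$ are supported in $[-n^C,n^C]$, and $\int w\le e^{(\log n)^C}$.
\end{itemize}
Admissibility is preserved by affine changes of variable with polynomially bounded coefficients.

\subsection{Rigidity}
\begin{lemma}\label{rig}
\textup{(a)} Under \textup{(A1)} and \textup{(A2)}, $\E\,\xi(S)\le e^{(\log n)^C}\int_Sw$ for every Borel set $S$.

\textup{(b)} For admissible gases, $\sup|h|\prec1$.
\end{lemma}

\begin{proof}
By (A1), $|U^m(z)-U^m(z')|\le n^C|z-z'|^{1/2}$ on $\mathbb C$. Choose $\ep=n^{-A}$ so small that $U^m$ oscillates by at most $1$ on discs of radius $\ep$, and that $m(I)\le1$ when $|I|\le\ep$. For a polynomial $P$ let $\Phi_P=\log|P|-U^m$. If $\Phi_P(z_0)\ge\sup\Phi_P-s$, then $|P|\le e^{s+1}|P(z_0)|$ on the disc $|z-z_0|\le\ep$. The Schwarz lemma then gives
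\begin{equation}\label{schwarz}
\Phi_P(z)\ge\Phi_P(z_0)-2\qquad\text{for }|z-z_0|\le\ep e^{-s}/20.
\end{equation}
Let $\Phi$ and $\Phi_i$ correspond to $\prod_k(z-x_k)$ and $\prod_{k\ne i}(z-x_k)$, and let $S_*$ and $S_i$ be their suprema. These functions are subharmonic off $\supp m$, and tend to $0$ and $-\infty$ respectively at infinity. So both suprema are attained on $\supp m$, and $S_*\ge0$.

Given the other particles, $x_i$ has density proportional to $e^{\beta\Phi_i}w$. By \eqref{schwarz} with $s=0$ and (A2), this density is at most
\[
e^{(\log n)^C}e^{\beta(\Phi_i-S_i)}w.
\]
This proves (a).

Now assume (A3), and let $s$ be a large power of $\log n$. Then the event that $\Phi_i(x_i)\ge S_i-s$ for all $i$ is overwhelming. Also $S_i\ge S_*-C\log n$. On this event, \eqref{schwarz} gives $\Phi\ge S_*-3s$ on the circles of radius $\ep_1=\ep e^{-s}/20$ about the particles. Away from the particles $\Phi$ is superharmonic, including at infinity. So the same bound holds everywhere outside these circles, and its value at infinity gives $S_*\le3s$.

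Hence $\Psi(z)=\int\log(z-x)\,d\eta(x)$ satisfies $|\Re\Psi|\le3s$ for $\Im z\ge\ep_1$. It follows that $|\Psi'(z)|\le Cs/\Im z$ for $\Im z\ge2\ep_1$. Since $|\Psi|\le1$ for $\Im z\ge n^C$, we get $|\Psi(x+2i\ep_1)|\le Cs^2$ for all real $x$.

The function $-\frac1\pi\Im\Psi$ is the Poisson integral of $h$. We have $|h|\le N$, and $h$ decreases by at most $1$ across an interval of length $\ep$. So its Poisson integral is at least $h(x)-2$ at $x+\frac\ep2+2i\ep_1$, and at most $h(x)+2$ at $x-\frac\ep2+2i\ep_1$. This proves (b).
\end{proof}

We use (b) through integration by parts:
\begin{equation}\label{ibp}
\int f\,d\eta\prec\TV(f),\qquad\iint K\,d\eta\,d\eta\prec\iint|\partial_x\partial_yK|.
\end{equation}
On the line, all such integrals are taken over $[-n^C,n^C]$.

\subsection{Weighted norms and the loop equation}
Let $d\ge n^{-C}$ be a $1$-Lipschitz function on the line, or a bounded one on the circle, and put $\|f\|_k=\max_{i\le k}\sup d^i|f^{(i)}|$.

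\begin{lemma}\label{norms}
The kernel $K_\psi(x,y)=\frac{\psi(x)-\psi(y)}{x-y}$ on the line, and the kernel $(\psi(x)-\psi(y))\cot\frac{x-y}2$ on the circle, satisfy
\[
|\partial_x^i\partial_y^kK|\le C\|\psi'\|_{i+k}\,d(x)^{-i}d(y)^{-k}.
\]
The Hilbert transform $\tilde f$ satisfies $\|\tilde f\|_k\prec\|f\|_{k+1}$. On the line we assume here that $\supp f\subset[-n^C,n^C]$.
\end{lemma}

\begin{proof}
If $|x-y|\le d(x)/2$, write $K_\psi=\int_0^1\psi'(sx+(1-s)y)\,ds$. Otherwise $d(x),d(y)\le3|x-y|$, and we differentiate the quotient directly. The circle is the same.

For $\tilde f$ near $x$, split $f$ with a cutoff at scale $d(x)$. The near part is controlled by one extra derivative. The $i$-th derivative of the far part is at most $C\|f\|_0\int_{|x-y|\ge d(x)/4}|x-y|^{-i-1}dy$, the integral being over $\supp f$.
\end{proof}

Let $\psi$ be smooth, with compact support in a region where $w$ and the density $m'$ of $m$ are smooth and positive. Put $g=\psi m'$ and $u=\log w+(\frac\beta2-1)\log m'$. For a smooth function $F$ of the particles let $\partial_\psi F=\sum_i\psi(x_i)\partial_iF$. Integration by parts in \eqref{Z} gives the loop equation
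\begin{gather}
\E\Big[F\Big(\beta\int U^{g'}d\eta-\int gu'\Big)\Big]=\E[\partial_\psi F]+\E[F\cA_\psi],\label{loop}\\
\cA_\psi=\frac\beta2\iint K_\psi\,d\eta\,d\eta+\int\Big(\big(1-\tfrac\beta2\big)\psi'+\psi\,(\log w)'\Big)d\eta.\notag
\end{gather}
Indeed, the divergence term produced by the integration by parts is
\[
\frac\beta2\iint K_\psi\,d\xi\,d\xi+\int\Big(\big(1-\tfrac\beta2\big)\psi'+\psi\,(\log w-\beta U^m)'\Big)d\xi.
\]
One substitutes $\xi=m+\eta$ and uses $\int K_\psi(\cdot,y)\,dm(y)=\psi(U^m)'-U^{g'}$.

\section{Local analysis near a marked point}\label{sec4}

In this section $n^c\le R\le n$, $\kappa\ge-\frac12$ and $\alpha\in\R$. We consider admissible gases of one of two forms.
\begin{itemize}
\item \emph{Interior form.} Here $\kappa\ge0$. For $R^{1/2}\le|y|\le R^2$, $m$ has density $|y|^\kappa$, and $w(y)$ is $|y|^\alpha$ times a constant that depends on the sign of $y$.
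\item \emph{Edge form.} The same holds for $R^{1/2}\le y\le R^2$. Moreover $m$ vanishes on $(-\infty,0)$ and $w$ vanishes on $(-\infty,-R^{1/2})$.
\end{itemize}
In the edge form, conditions on $|y|$ in the constructions below concern only $y>0$. Nothing but admissibility is required in the core $|y|\le R^{1/2}$. For $y<0$ we read $\xi((0,y])$ as $-\xi((y,0])$, and likewise for $m$.

\begin{proposition}\label{local}
There is $c_1=c_1(\beta)>0$ such that, if two gases of the same form coincide on $[-R^2,R^2]$, then
\[
\E\,\xi((0,y])-\E'\xi((0,y])\prec R^{-c_1}\qquad\text{uniformly for }|y|\le R^{1/2}.
\]
\end{proposition}

Primes refer to the second gas in what follows, except on functions that are being differentiated.

\subsection{Windows}
Put $L_1=R^{0.95}$, $L_2=R^{0.9}$, $M(y)=m((0,y])$ and $N_\pm=\lfloor|M(\pm R)|\rfloor$. Let $\hat J=(A,B)$ be $(-R-L_2,R+L_2)$ in the interior form and $(-2L_2,R+L_2)$ in the edge form. For $y\in\hat J$,
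\[
P(y,s)=\frac1\pi\sqrt{\frac{(y-A)(B-y)}{(s-A)(s-B)}}\,\frac1{|y-s|},\qquad s\notin\hat J,
\]
is a probability density in $s$. It is the Poisson kernel of the half-Laplacian \cite{La}. That is, if a bounded function $G_0$ on $\R\setminus\hat J$ is extended by $G_0(y)=\int P(y,s)G_0(s)\,ds$, then $G_0$ is smooth in $\hat J$ and
\begin{equation}\label{harm}
\pv\int\frac{G_0(s)-G_0(y)}{(s-y)^2}\,ds=0,\qquad y\in\hat J.
\end{equation}

In the interior form, we cut off and normalize $P(0,\cdot)$. This gives a smooth probability density $\varpi$, supported in $R+L_1\le|y|\le R^{3/2}$, with $\|\varpi-P(0,\cdot)\|_{L^1}\le CR^{-1/40}$ and $\TV(\varpi)\le C/L_1$. Define
\[
Y=\int\varpi(y)\big(\xi((-\infty,y])-M(y)\big)dy,\qquad i_0=\lfloor Y\rfloor,\qquad z=Y-i_0.
\]
In the edge form put $i_0=z=0$. In both forms let
\[
H(y)=\xi((-\infty,y])-i_0-M(y).
\]
The function $H$ differs from $h$ by a constant. Since $\int\varpi H=z$ in the interior form and $H=h$ in the edge form, $\sup|H|\prec1$.

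Label the particles in increasing order. The \emph{window} consists of those with labels in $(i_0-N_-,i_0+N_+]$. They lie in $J=(b_-,b_+)$, where $b_+=x_{i_0+N_++1}$ and $b_-=x_{i_0-N_-}$, except that $b_-=-L_2$ in the edge form.

We condition first on the particles in $|y|\ge R+L_1$, which determines $i_0$ and $z$, and then on all particles outside the window. Call the conditioning \emph{good} if $|H|\le\sD$ outside $J$, including the one-sided limits at $b_\pm$. Here $\sD$ is a large power of $\log n$, chosen so that good conditionings are overwhelming for both gases. For a good conditioning, the walls that are particles lie within $O_\prec(R^{1/2})$ of $\pm R$. The conditional law $\mathbb P_J$ of the window has density proportional to
\begin{equation}\label{window}
\Pi(x)^\beta\prod_ie^{\beta U^q(x_i)}w(x_i)\one_J(x_i),\qquad q=\xi|_{J^c}-m.
\end{equation}
Let $Q$ be the primitive of $q$ that equals $-N_--M$ on $J$. Then $Q=H$ to the left of $J$, and $Q=H-N_--N_+$ to the right.

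\subsection{Comparison of two windows}
\begin{lemma}\label{barrier}
Take good conditionings of the two gases, and put $\ep=|z-z'|+R^{-1/40}$. Then
\[
\E_JH(y)\le\E'_{J'}H'(y)+O_\prec(\ep)\qquad\text{for }|y|\le R^{1/2}.
\]
\end{lemma}

\begin{proof}
We construct a law $\mathbb P^+$ that lies to the right of $\mathbb P'_{J'}$ and is almost an image of $\mathbb P_J$.

\emph{Step 1: the barrier.} Let $G_0=-3\sD$ for $R+L_2\le|y|\le R+L_1$, and let $G_0=H'-H$ on the rest of $\R\setminus\hat J$. Extend $G_0$ to $\hat J$ with the kernel $P$. The formula for $P$ gives three properties.
\begin{itemize}
\item[(i)] $G_0\le-2\sD$ for $R-L_2\le|y|\le R+L_1$. Indeed, from such a point of $\hat J$, the set where the exterior data differ from $-3\sD$ has mass $O((L_2/L_1)^{1/2})$.
\item[(ii)] $G_0^{(k)}\prec L_2^{-k}$ at points of $\hat J$ at distance at least $L_2/3$ from $\partial\hat J$.
\item[(iii)] $G_0\prec\ep$ on $[-2L_2,2L_2]$, and $G_0^{(k)}\prec\ep L_2^{-k}$ there at distance at least $L_2/2$ from $\partial\hat J$. In the interior form this holds because $G_0(0)=z'-z+O_\prec(R^{-1/40})$ and $G_0^{(k)}\prec R^{-k}$ on $[-R/2,R/2]$. In the edge form, the data vanish to the left of $\hat J$, and the right side has mass $O((L_2/R)^{1/2})$.
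\end{itemize}
Take cutoffs $\chi_0,\chi_1$ that are smooth on the scale $L_2$. The first equals $1$ on $[-L_2,L_2]$, or on $(-\infty,L_2]$ in the edge form, and vanishes for $|y|\ge2L_2$. The second equals $1$ for $|y|\le R+L_2/3$ and vanishes for $|y|\ge R+2L_2/3$. Put
\[
G=(1-\chi_0)G_0,\qquad g=-\chi_1G.
\]
Define a diffeomorphism $T$ by $M\circ T^{-1}=M-g$ on $\supp g$, and $T=\mathrm{id}$ elsewhere. In particular $T$ fixes $[-L_2,L_2]$ pointwise. Let $\mathbb P^+$ be the law \eqref{window} with $J$ and $q$ replaced by
\[
J^+=T(J),\qquad q^+=T_\#q+dG.
\]
The measure $q^+$ has primitive $Q^+=Q\circ T^{-1}+G$.

We have $(U^{dG})'(y)=-\pv\int\frac{G(s)-G(y)}{(s-y)^2}ds$. By \eqref{harm}, only $\chi_0G_0$ contributes to this on $J^+$. So (iii) gives $(U^{dG})'(y)\prec\ep L_2/(L_2+|y|)^2$ there, and
\begin{equation}\label{UG}
\TV_{J^+}(U^{dG})\prec\ep.
\end{equation}

\emph{Step 2: monotonicity.} By (i), $g\ge2\sD$ near the walls that are particles. Since $|M(b_\pm)\mp N_\pm|\le\sD$ for both gases, $T(b_\pm)\ge b'_\pm$. We claim that $Q^+\le Q'$ everywhere, with equality on $J^+\cap J'$.

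Where $\chi_1=1$ we have $Q^++M=(Q+M)\circ T^{-1}$. The functions $Q+M$ and $Q'+M$ are nondecreasing there, and equal $-N_-$ on $J$ and $J'$ respectively. This proves the claim on $J^+\cup J'$. At the remaining points,
\[
Q^+-Q'=H\circ T^{-1}-H'+G.
\]
This is at most $0$ by (i) when $R-L_2\le|y|\le R+L_1$, and it vanishes otherwise.

Consequently, on $J^+\cap J'$,
\[
(U^{q^+}-U^{q'})'(x)=-\int\frac{(Q^+-Q')(s)}{(x-s)^2}\,ds\ge0.
\]
For increasing vectors we have $\Pi(x\wedge y)\Pi(x\vee y)\ge\Pi(x)\Pi(y)$, as one checks for each pair of indices. So the densities $p'$ and $p^+$ of the ordered windows satisfy
\[
p'(x\wedge y)\,p^+(x\vee y)\ge p'(x)\,p^+(y).
\]
By the Holley-Preston inequality \cite{Pr}, this condition implies that $\mathbb P^+$ stochastically dominates $\mathbb P'_{J'}$. The number of window particles below $y$ is a decreasing function of their positions. Its mean is therefore smaller under $\mathbb P^+$ than under $\mathbb P'_{J'}$.

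\emph{Step 3: change of variables.} Use the weight $d(y)=L_2+\operatorname{dist}(y,[-2R,2R])$, for which $\int dy/d\prec R^{0.1}$. The density of $m$ is at least $cR^{-1/2}$ on $\supp g$, so (ii) gives $\|T'-1\|_2\prec R^{-0.4}$. By Lemma \ref{norms}, the kernel $\mathsf k(x,s)=\log\frac{T(x)-T(s)}{x-s}$ satisfies
\begin{equation}\label{kbound}
\iint|\partial_x\partial_s\mathsf k|+\sup_x\TV(\mathsf k(x,\cdot))+\TV(\log T')\prec R^{-0.2}.
\end{equation}
With $\eta=\xi|_J+q$, the density of $T^{-1}_\#\mathbb P^+$ with respect to $\mathbb P_J$ is a constant times the exponential of
\[
\frac\beta2\iint\mathsf k\,d\eta\,d\eta+\int_J\Big(\big(1-\tfrac\beta2\big)\log T'+\alpha\,\mathsf k(\cdot,0)+\beta\,U^{dG}\circ T\Big)d\xi.
\]
By \eqref{UG} and \eqref{kbound}, this is a constant plus $O_\prec(\ep)$ on any event of the form $\{\sup_J|H|\le(\log n)^C\}$. We show that such an event is overwhelming under both laws.

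Let $m_J$ be the multiple of $m|_J$ with mass $N_-+N_+$. The two masses differ by $O_\prec(1)$. Then $\mathbb P_J$ is the law of the gas $(m_J,w_J)$, where $w_J=e^{\beta U^{q+m_J}}w\one_J$. The measure $q+m_J$ has a primitive that is $O_\prec(1)$. Hence $U^{q+m_J}\prec1$ at distance at least $n^{-A}$ from $J^c$, for each fixed $A$. The upper bound persists up to the walls, because approaching a wall only decreases the distances to the particles behind it. So $(m_J,w_J)$ is admissible.

Similarly, $\mathbb P^+$ is the law of a gas $(T_\#m_J,w^+)$ with
\[
\log\frac{w^+(T(x))}{w_J(x)}=\beta\int\mathsf k(x,s)\,d(q+m_J)(s)+\beta\,U^{dG}(T(x))+\alpha\,\mathsf k(x,0).
\]
This is a constant plus $O_\prec(1)$, so this gas is admissible too, after normalizing $w^+$. Lemma \ref{rig} now applies to both.

It follows that $T^{-1}_\#\mathbb P^+$ and $\mathbb P_J$ are at total variation distance $O_\prec(\ep)$, and that $H(y)\prec1$ under both. Since $T(y)=y$ for $|y|\le R^{1/2}$, the lemma follows from Step 2.
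\end{proof}

\subsection{Equidistribution of the phase}
\begin{lemma}\label{zero}
In the interior form, $\sup_{0\le x\le1}|\mathbb P(z\le x)-x|\prec R^{-c}$, with $c=c(\beta)>0$.
\end{lemma}

\begin{proof}
Let $g(y)=g_0(\log|y|/\log R)$, where $g_0$ is smooth, supported in $(\frac12,2)$ and equal to $1$ on $[1,\frac32]$. Put $\psi=g|y|^{-\kappa}$ and
\[
X=\beta\int U^{g'}d\eta-\int gu',\qquad\varsigma=-\beta\iint\log|x-y|\,g'(x)g'(y)\,dx\,dy.
\]
Up to a constant factor, $\varsigma$ is the Dirichlet energy of the harmonic extension of $g$ to the half-plane. Comparing with the radial extension gives $0\le\varsigma\le C/\log R$.

Apply \eqref{ibp} and Lemma \ref{norms} with $d(y)=R^{1/2}+|y|$. Since $g=1$ on $\supp\varpi$, we obtain
\[
\cA_\psi\prec R^{-1/2},\qquad\partial_\psi X=\varsigma+O_\prec(R^{-1/2}),\qquad\partial_\psi Y=-\int\psi\varpi\,d\xi=-1+O_\prec(R^{-1/2}).
\]
For an integer $k\ge1$ let $\varphi(s)=\E\,e^{i(2\pi kY+sX)}$. By \eqref{loop}, for $s\ge0$,
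\[
\varphi'(s)=(2\pi k-\varsigma s)\varphi(s)+O_\prec\big((k+s)R^{-1/2}\big).
\]
Integrate this on $[0,s_*]$ with $s_*=ck\log R$, where $c$ is so small that $\varsigma s_*\le2\pi k$. On that interval the integrating factor $e^{-2\pi ks+\varsigma s^2/2}$ is at most $e^{-\pi ks}$. Hence
\[
|\E\,e^{2\pi ikY}|\le R^{-c}+O_\prec(k^2R^{-1/2}).
\]
The Erd\H{o}s-Tur\'an inequality concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
By Lemma \ref{zero}, the two conditionings can be coupled so that $|z-z'|$ has mean $O_\prec(R^{-c})$. In the edge form $z=z'=0$. Lemma \ref{barrier} also holds with the two gases exchanged. Apply both versions at $y$ and at $0$, use $H(y)-H(0)=\xi((0,y])-M(y)$, and average over the conditionings.
\end{proof}

\section{Starting point of integration}\label{sec5}

\begin{lemma}\label{selberg}
Let $m$ be $n$ times the arcsine law, let $w=(1-x^2)^{\frac\beta4-\frac12}$ on $[-1,1]$, and put $Z_n=Z(m,w)$. Then
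\[
\log Z_n=\Xi_\beta n+\big(\tfrac\beta2-1\big)n\log\tfrac n\pi-\tfrac14\log n+\mathrm{const}+O(n^{-1}).
\]
\end{lemma}

\begin{proof}
Put $b=\beta/2$. Since $U^m=-n\log2$ on $[-1,1]$, Selberg's integral \cite{FW} and the duplication formula give
\[
\frac{Z_{n+1}}{Z_n}=\frac{\pi\,2^b\,\Gamma(b(n+\frac12)+\frac12)\,\Gamma(b(n+1)+1)}{(n+1)\,\Gamma(1+b)\,\Gamma(bn+\frac12)\,\Gamma(b(n+\frac12)+1)}.
\]
By Stirling's formula, the logarithm of this ratio is
\[
\log\frac{\pi(2b)^b}{\Gamma(1+b)}+(b-1)\log(n+\tfrac12)-\frac1{4n}+O(n^{-2}).
\]
It remains to sum over $n$.
\end{proof}

\section{Integration in $W$ and $V$ for slowly varying weights}\label{sec6}

Put $x=\cos\theta$ with $\theta\in[0,\pi]$, and extend functions of $x$ to even periodic functions of $\theta$. We consider Jacobi-type gases
\begin{equation}\label{jac}
dm=\sigma(\theta)\,d\theta,\qquad w=e^{v}(1-x^2)^{\frac\beta4-\frac12}\one_{[-1,1]},\qquad u=v+\big(\tfrac\beta2-1\big)\log\sigma,
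\end{equation}
where $\sigma>0$ and $v$ are smooth, and $m$ has mass $n$. This $u$ agrees with the one in \eqref{loop}.

Fix distinct points $\theta_j\in[0,\pi]$, among them $0$ and $\pi$. Given scales $\ep_j\in[n^{-C},1]$, let $d(\theta)=\min_j(\ep_j+|\theta-\theta_j|)$ on $[0,\pi]$, so that $\int d\theta/d\prec1$. We call the gas \emph{slowly varying} if, for some $c_0>0$ and every $k$,
\begin{equation}\label{slow}
\sigma\le Cn,\qquad\sigma d\ge n^{c_0},\qquad\|\log\sigma\|_k+\|v\|_k\prec1.
\end{equation}
Such gases are admissible. Define
\begin{equation}\label{F}
\mathcal F(\sigma,v)=\Xi_\beta n+\int u\,dm+\frac1\beta B(u,u)-\frac18\log\big(\sigma(0)\sigma(\pi)\big).
\end{equation}

\begin{proposition}\label{smooth}
Assume \eqref{slow}, and that the masses of $m$ between consecutive points $\theta_j$ are fixed positive multiples of $n$. Then
\[
\log Z(m,w)=\mathcal F(\sigma,v)+\Xi'_\beta+O_\prec(n^{-c_0}),
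\]
where $\Xi'_\beta$ depends only on $\beta$.
\end{proposition}

\subsection{Means and covariances}
In the variable $\theta$, the loop equation \eqref{loop} holds for every smooth odd periodic $\psi$, with $g=\psi\sigma$ and
\begin{gather*}
U^{g'}(\theta)=\int_0^\pi\log|\cos\theta-\cos\phi|\,g'(\phi)\,d\phi,\qquad
\cA_\psi=\frac\beta2\iint K_\psi\,d\eta\,d\eta+\int\big((1-\tfrac\beta2)\psi'+\psi v'\big)d\eta,\\
K_\psi(\theta,\phi)=\tfrac12\big(\psi(\theta)-\psi(\phi)\big)\cot\tfrac{\theta-\phi}2+\tfrac12\big(\psi(\theta)+\psi(\phi)\big)\cot\tfrac{\theta+\phi}2.
\end{gather*}
The derivation is the same. The term $\frac\beta2\psi\cot\theta$ coming from the factor $(\sin\theta)^{\beta/2}$ in $w\,dx$ cancels against the diagonal value $K_\psi(\theta,\theta)=\psi'+\psi\cot\theta$. We will also use the expansion
\begin{equation}\label{cheb}
\log|\cos\theta-\cos\phi|=-\log2-2\sum_{k\ge1}\frac{\cos k\theta\cos k\phi}k.
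\end{equation}

For $f=\sum f_k\cos k\theta$ let $\tilde f=\sum f_k\sin k\theta$. Then $U^{\tilde f'}=-\pi(f-f_0)$ and $\int_0^\pi\tilde ff_*'\,d\theta=-2\pi B(f,f_*)$. By Lemma \ref{norms}, the second identity gives
\begin{equation}\label{Bbound}
B(f,f_*)\prec\|f\|_1\|f_*\|_1.
\end{equation}
Write $\eta(f)=\int f\,d\eta$, and let $\bar\eta$ be the signed measure defined by $\bar\eta(f)=\frac2\beta B(f,u)$. With $\psi_f=\tilde f/\sigma$, the loop equation reads
\begin{equation}\label{loop2}
\beta\pi\,\E\big[F\,(\eta(f)-\bar\eta(f))\big]=-\E[\partial_{\psi_f}F]-\E[F\cA_{\psi_f}].
\end{equation}
By \eqref{slow}, \eqref{ibp} and Lemma \ref{norms}, $\cA_{\psi_f}\prec n^{-c_0}\|f\|_4$. Taking $F=1$, we obtain
\begin{equation}\label{mean}
\E\,\eta(f)=\bar\eta(f)+O_\prec(n^{-c_0}\|f\|_4).
\end{equation}

Next let $K=\sum K_{kl}\cos k\theta\cos l\phi$ be a smooth kernel, and put $\|K\|=\max_{i,k\le4}\sup d(\theta)^id(\phi)^k|\partial_\theta^i\partial_\phi^kK|$. We claim that
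\begin{equation}\label{cov}
\E\iint K\,d\eta\,d\eta=\iint K\,d\bar\eta\,d\bar\eta+\frac1{2\beta}\sum_kkK_{kk}+O_\prec(n^{-c_0}\|K\|).
\end{equation}
To see this, apply \eqref{loop2} with $f=\cos k\theta$ and $F=\eta(\cos l\theta)$, multiply by $K_{kl}$, and sum. The result is the exact identity
\[
\E\iint K\,d(\eta-\bar\eta)(\theta)\,d\eta(\phi)=\frac1{2\beta}\sum_kkK_{kk}-\frac1{\beta\pi}\E\Big[\eta\Big(\frac{\partial_\phi\tilde K|_{\phi=\theta}}\sigma\Big)+\cA_{\psi_{f}}\Big].
\]
Here $\tilde K$ is the conjugate of $K$ in $\theta$, and now $f=\int K(\cdot,\phi)\,d\eta(\phi)$. We have $\|f\|_4\prec\|K\|$, and the function inside $\eta$ has total variation $O_\prec(n^{-c_0}\|K\|)$. So the last expectation is $O_\prec(n^{-c_0}\|K\|)$. Finally, apply \eqref{mean} to $\int K(\theta,\cdot)\,d\bar\eta(\theta)$, whose norm $\|\cdot\|_4$ is $O_\prec(\|K\|)$ by \eqref{Bbound}. This proves \eqref{cov}.

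\subsection{Integration in $v$}
Along the path $v_s=sv$, \eqref{diff} and \eqref{mean} give
\[
\partial_s\log Z=\int v\,dm+\frac2\beta B(v,u_s)+O_\prec(n^{-c_0})=\partial_s\mathcal F+O_\prec(n^{-c_0}).
\]
So it is enough to prove Proposition \ref{smooth} for $v=0$.

\subsection{Integration in $\sigma$}
Let $v=0$, and consider a path with $\dot\sigma=-g'$, where $g=\psi\sigma$ is odd and periodic. By \eqref{diff} and the loop equation with $F=1$,
\[
\partial_s\log Z=\int gu'\,d\theta+\E\cA_\psi,\qquad\text{and}\qquad\int gu'\,d\theta=\partial_s\int u\,dm.
\]
We evaluate $\E\cA_\psi$ with \eqref{mean} and \eqref{cov}, using $\|K_\psi\|\le C\|\psi'\|_8$.

By \eqref{cheb}, $U^{\bar\eta}=-u/\beta+\mathrm{const}$. Therefore
\[
\frac\beta2\iint K_\psi\,d\bar\eta\,d\bar\eta=\beta\int\psi\,(U^{\bar\eta})'\,d\bar\eta=-\bar\eta(\psi u').
\]
For $\psi=\sin i\theta$ with $i\in\N$, \eqref{cheb} shows that the diagonal coefficients of $K_\psi$ are $(K_\psi)_{kk}=2\cdot\one_{i=2k}$ for $k\ge1$. By linearity, $\sum_kk(K_\psi)_{kk}=\frac12(\psi'(0)+\psi'(\pi))$ for every $\psi$. Hence
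\[
\E\cA_\psi=\bar\eta\big((1-\tfrac\beta2)\psi'-\psi u'\big)+\frac{\psi'(0)+\psi'(\pi)}8+O_\prec(n^{-c_0}\|\psi'\|_8).
\]
Now $\dot u=(1-\frac\beta2)\psi'-\psi u'$, and $\partial_s\log\sigma=-\psi'$ at $0$ and at $\pi$. We conclude that
\begin{equation}\label{dsigma}
\partial_s(\log Z-\mathcal F)\prec n^{-c_0}\|\psi'\|_8.
\end{equation}

Choose $\sigma_1$ equal to $n$ times a fixed smooth positive even periodic function, with the same masses as $\sigma$ between consecutive points $\theta_j$. The path $\sigma_s=(1-s)\sigma+s\sigma_1$ satisfies \eqref{slow}, up to a constant factor in the lower bound. The function $g=\int_0^\theta(\sigma-\sigma_1)$ vanishes at each $\theta_j$, so $|g|\le Cnd$. Therefore
\[
\|\psi'\|_8\prec\sup\frac n{\sigma_s}\le\min\Big(\frac Cs,\,n^C\Big),
\]
and the integral of \eqref{dsigma} over $[0,1]$ is $O_\prec(n^{-c_0})$.

Finally, interpolate linearly from $\sigma_1$ to $n/\pi$, now with $d=1$. The error is $O_\prec(n^{-1})$. For $\sigma=n/\pi$, Proposition \ref{smooth} is Lemma \ref{selberg}. This completes its proof. \qed

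\section{Integration near the marked points}\label{sec7}

We prove the following uniform version of Theorem \ref{thm1}. The theorem follows from it, because by Lemma \ref{rig}(a), restricting the particles to a compact neighbourhood of $[-1,1]$ in $\cI$ changes $D_n$ by a factor $1+O(e^{-cn})$.

\begin{proposition}\label{unif}
Let $\cI$ be compact and let $V$ be as in Theorem \ref{thm1}. Then \eqref{main} holds uniformly for functions $W$, possibly depending on $n$, each of whose derivatives (of order $0,1,2,\dots$) is $O_\prec(1)$.
\end{proposition}

The gas in \eqref{DZ} is admissible, as are all gases constructed in this section. Near $t_j$ we use the coordinate $y=(x-t_j)/\ell_j$, with the sign reversed at the right edge, and we often drop the index $j$. The \emph{model} of type $\tau$ is
\[
\rho_\tau(y)=|y|^\kappa,\qquad w_\tau(y)=|y|^\alpha e^{\gamma\one_{y<0}},
\]
with the following change for $y<0$ at an edge. There $\rho_\tau=0$, and $w_\tau=0$ at a hard edge, while $w_\tau=|y|^\alpha\exp(-\frac{\beta\pi}{\kappa+1}|y|^{\kappa+1})$ at a soft edge. In the coordinate $y$, the measure $m$ has density $\rho_\tau(y)(1+O(\ell|y|))$. Moreover, for a constant $\lambda$,
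\[
w=\lambda\,w_\tau(y)\exp O_\prec\big(\ell|y|(1+|y|^{\kappa+1})\big).
\]
At each marked point we choose scales $R\asymp n^{\epsilon}$ and $r\asymp n^{\epsilon'}$. The exponents depend only on $\beta$ and $\tau$. We take $\epsilon$ small, and then $\epsilon'$ small compared with $c_1\epsilon$.

We use the following consequence of M. Riesz's theorem. If $\nu$ has zero mass, support in $[-L,L]$ and a density in $L^{3/2}$, then
\begin{equation}\label{riesz}
\TV(U^\nu)\le CL^{1/3}\|\nu\|_{L^{3/2}},\qquad|(U^\nu)'(y)|\le\frac{CL\|\nu\|_{L^1}}{y^2}\quad\text{for }|y|\ge2L.
\end{equation}

\subsection{Reduction to the model}
Let $\chi$ be smooth, equal to $1$ on $[-R^2,R^2]$ and supported in $[-2R^2,2R^2]$, obtained by scaling a fixed cutoff. Let $M$ and $M_\tau$ be the primitives of $m$ and $\rho_\tau$ that vanish at $y=0$. Replace
\[
M\ \text{ by }\ M+\chi(M_\tau-M),\qquad w\ \text{ by }\ w^{1-\chi}(\lambda w_\tau)^\chi.
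\]
Interpolate linearly in $M$ and in $\log w$. By \eqref{diff}, \eqref{ibp} and \eqref{riesz}, $\log Z$ changes by $O_\prec(\ell R^C)$, with $C=C(\kappa)$. This is $O(n^{-c})$ if $\epsilon$ is small.

At a soft edge we then set $w=0$ for $y<-R^{1/2}$. By Lemma \ref{rig}(a), this changes $\log Z$ by $O(e^{-n^c})$. We perform these operations at all marked points.

\subsection{Smoothing}
For each type, fix profiles $\rho^\flat$ and $w^\flat$ as follows. At an interior point they are smooth and positive, and equal to $\rho_\tau,w_\tau$ for $|y|\ge1$. At an edge they vanish for $y<0$ and equal $\rho_\tau,w_\tau$ for $y\ge1$, and both $y^{1/2}\rho^\flat$ and $y^{1/2-\beta/4}w^\flat$ are smooth and positive on $[0,\infty)$. In all cases we require $\int_0^{\pm1}\rho^\flat=\int_0^{\pm1}\rho_\tau$.

At each marked point in turn, we replace the model by
\[
r^\kappa\rho^\flat(y/r),\qquad r^\alpha w^\flat(y/r).
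\]
In particular, every edge becomes hard. Let $\Lambda_j$ be the value of $\log Z$ before the replacement at $t_j$, minus its value after.

\begin{lemma}\label{cost}
Consider two instances of this construction, possibly with different $V$ and $W$, whose numbers of particles lie in $[n/2,2n]$. Suppose that a point of the first and a point of the second have the same type and are treated with the same $R$ and $r$. Then the corresponding quantities $\Lambda$ differ by $O(n^{-c})$.
\end{lemma}

\begin{proof}
Divide $w$ by $\lambda$, and interpolate $m$ and $w$ linearly between the gases before and after the replacement. For every $s\in[0,1]$, the two resulting gases satisfy the assumptions of Proposition \ref{local}, with uniform constants. The functions $U^{\dot m}$ and $f_s=\dot w/w_s$ in \eqref{diff} are the same for both.

By scaling and \eqref{riesz}, $\TV(U^{\dot m})\le Cr^{\kappa+1}$, and the variation of $U^{\dot m}$ outside $[-R^{1/2},R^{1/2}]$ is at most $Cr^{\kappa+2}R^{-1/2}$.

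The function $f_s$ is supported in $[-R^{1/2},R^{1/2}]$. Beyond a soft edge it equals $-1/(1-s)$ there. On $\supp m$ it equals $\frac{X-1}{1-s+sX}$, where $X=(w^\flat/w_\tau)(y/r)$. This is a monotone function of $X$ with range in $[-\frac1{1-s},\frac1s]$, and its derivative with respect to $\log X$ is at most $\frac1{4s(1-s)}$. On each side of $0$, $X$ is a power of $|y|/r$ times a smooth positive function of $y/r$. Hence $\TV(f_s)\le\frac C{s(1-s)}$.

Integrate by parts in \eqref{diff}. Use Proposition \ref{local} for $|y|\le R^{1/2}$ and Lemma \ref{rig}(b) elsewhere. The two values of $\partial_s\log Z$ then differ by
\[
O_\prec\Big(\frac{r^{\kappa+2}(R^{-c_1}+R^{-1/2})}{s(1-s)}\Big).
\]
By Lemma \ref{rig}(a), each of them is also at most $e^{(\log n)^C}$ in absolute value. Use the second bound when $\min(s,1-s)\le e^{-2(\log n)^C}$, and the first otherwise. The lemma follows if $\epsilon'$ is small enough.
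\end{proof}

\subsection{Evaluation for the smoothed gas}
After all replacements the gas has the form \eqref{jac}. Put $\theta_j=\arccos t_j$, and let $\ep_j=\ell_jr_j/\sin\theta_j$ at interior points and $\ep_j=(2\ell_jr_j)^{1/2}$ at edges. Near $\theta_j$ we have $\sigma\asymp nd^{\kappa_j}$ at an interior point and $\sigma\asymp nd^{2\kappa_j+1}$ at an edge. Thus $\sigma d\ge c\min_jr_j^{\kappa_j+1}$, and \eqref{slow} holds. The masses between the marked points have not changed. So Proposition \ref{smooth} applies.

We now evaluate \eqref{F} up to $O(n^{-c})$. We call a term \emph{local} if it depends only on $\beta$, $\tau_j$ and $r_j$ for a single $j$. For the original gas,
\[
u=\big(\tfrac\beta2-1\big)\log n+W_\beta+\sum_jf_j,\qquad f_j=a_j\log|x-t_j|+\gamma_j\one_{x<t_j}.
\]
The reduction to the model adds to $u$ a function whose norm $\|\cdot\|_1$ is $O(n^{-c})$. The smoothing at $t_j$ adds $E_j(y/r_j)$, where
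\[
E_j=\log\frac{w^\flat}{w_\tau}+\Big(\frac\beta2-1\Big)\log\frac{\rho^\flat}{\rho_\tau}
\]
vanishes for $|y|\ge1$.

\emph{The terms $\Xi_\beta n+\int u\,dm$.} For the original gas they equal $(\frac\beta2-1)n\log n+C_2n$. The reduction to the model changes them by $O_\prec(\ell R^C)$. The smoothing changes them by local terms, since it preserves mass.

\emph{The edge terms.} At an edge, $\sigma$ equals $\ell_j^{-1/2}$ times a local factor. So each edge contributes $\frac1{16}\log\ell_j$ and a local term.

\emph{The term $B(u,u)$.} In $E_j(y/r_j)$, replace $y/r_j$ by $-(\theta-\theta_j)/\ep_j$ at an interior point, and by $(\theta-\theta_j)^2/\ep_j^2$ at an edge. The sum of $E_j(y)$ and $a_j\log|y|+\gamma_j\one_{y<0}$ is smooth. So this replacement changes $u$ by $O(\ep_j)$ in the norm $\|\cdot\|_1$, which is negligible by \eqref{Bbound}.

The $k$-th cosine coefficient of $f_j$ is $\frac2k\Re(e^{ik\theta_j}z_j)$, where $z_j=-a_j+i\gamma_j/\pi$. After adding $E_j$ it becomes $\frac2k\Re\big(e^{ik\theta_j}\phi_j(k\ep_j)\big)$, where
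\[
\phi_j(s)=z_j+\frac s\pi\int_\R E_j(-y)e^{isy}dy\quad\text{(interior)},\qquad
\phi_j(s)=z_j+\frac s\pi\int_0^\infty E_j(y^2)\cos(sy)\,dy\quad\text{(edge)}.
\]
The function $\phi_j$ is smooth on $[0,\infty)$ and depends only on $\beta$ and $\tau_j$. It decreases rapidly, as do its derivatives, because $\phi_j(s)/s$ is, for $s>0$, the Fourier transform of a smooth function with logarithmic tails. We have
\[
\sum_{k\ge1}\frac{|\phi_j(k\ep_j)|^2}k=|z_j|^2\log\frac1{\ep_j}+\text{local}+O(\ep_j).
\]
Every other sum that arises from a pair of marked points contains a factor $e^{ik\vartheta}/k$ with $\vartheta\notin2\pi\Z$. Summation by parts shows that in such a sum, $\phi_j(k\ep_j)$ may be replaced by $z_j$, with error $O(n^{-c})$. The same replacement is allowed in the terms involving $W_\beta$, whose coefficients decrease rapidly.

The diagonal term of an interior point is therefore, up to local terms,
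\[
\frac{|z_j|^2}2\log\frac1{\ep_j}-\frac12\Re\big(z_j^2\log(1-e^{2i\theta_j})\big)
\equiv\frac{|z_j|^2}2\log\frac1{\ell_j}+\frac{\gamma_j^2}{2\pi^2}\log(1-t_j^2)+\frac{a_j\gamma_j}\pi\arcsin t_j.
\]
That of an edge is $\frac{a_j^2}2\log\frac1{\ell_j}$. The remaining terms are
\[
B(W_\beta,W_\beta)+2\sum_jB(W_\beta,f_j)+2\sum_{j<k}B(f_j,f_k).
\]
They are computed from \eqref{cheb} and the following identities, in which $t=\cos\theta$, $t'=\cos\theta'$, $t\ne t'$ and $|t'|<1$:
\begin{gather*}
\sum_{k\ge1}\frac{\sin k\theta\sin k\theta'}k=\frac12\log\frac{1-tt'+\sin\theta\sin\theta'}{|t-t'|},\qquad
\sum_{k\ge1}\frac{\cos k\theta\sin k\theta'}k=\frac{\arcsin t'}2+\frac\pi4\operatorname{sgn}(t-t'),\\
\tilde f(\theta')=\frac{\sin\theta'}\pi\,\pv\!\int_{-1}^1\frac{f(x)\,dx}{(x-t')\sqrt{1-x^2}}.
\end{gather*}
The result is the explicit part of $C_3\log n+C_4$.

\subsection{The local constants}
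Let $\mathcal R_n$ be $\log D_n$ minus all the terms of \eqref{main} other than the $\log\mathsf C_\beta(\tau_j)$ and the error. Assign half of $\Xi'_\beta$ to each edge. We have shown that
\begin{equation}\label{Rn}
\mathcal R_n=\sum_j\big(\Lambda_j+\lambda_{\tau_j}(r_j)\big)+O(n^{-c}),
\end{equation}
where $\lambda_\tau(r)$ collects the local terms.

For each type $\tau$, fix once and for all a reference problem, with $W=0$, that contains a point of this type. Let $\Gamma_k(\tau)$ be the value of $\Lambda+\lambda_\tau(r)$ at that point for $n=2^k$, $R=2^{k\epsilon}$ and $r=2^{k\epsilon'}$.

If $2^k\le n\le2^{k+1}$, we may use at each marked point either the scales of index $k$ or those of index $k+1$. By \eqref{Rn} and Lemma \ref{cost},
\[
\mathcal R_n=\sum_j\Gamma_{k_j}(\tau_j)+O(n^{-c})\qquad\text{for every choice of }k_j\in\{k,k+1\}.
\]
Changing a single $k_j$ gives $\Gamma_{k+1}(\tau_j)-\Gamma_k(\tau_j)=O(2^{-ck})$. So $\Gamma_k(\tau)$ converges geometrically to a finite limit, which we call $\log\mathsf C_\beta(\tau)$. This proves Proposition \ref{unif} and Theorem \ref{thm1}. \qed

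\section{Several cuts and exterior points}\label{sec8}

Let $I_i$ be the cuts, let $\mu_i=\mu|_{I_i}$, and let $\mathfrak a_i$ be the arcsine law on $I_i$. Let $C_3^{(i)}$ and $C_4^{(i)}$ be given by the formulas of Theorem \ref{thm1} for the measure $\mu_i$, which we do not normalize, after the increasing affine map of $I_i$ onto $[-1,1]$. The factors of $\omega$ that belong to other cuts are included in $W$. Put
\[
u_\circ=W+\log\omega+\big(\tfrac\beta2-1\big)\log\rho,\qquad u=u_\circ+\big(\tfrac\beta2-1\big)\log n.
\]

Choose small disjoint compact neighbourhoods in $\cI$ of the cuts and of the exterior points, and call them $J_i$ and $J_l'$. By Lemma \ref{rig}(a) we may restrict the particles to their union, and the gas is then admissible. So the event $\mathcal E=\{\sup|h|\le\sD\}$ is overwhelming for a suitable power $\sD$ of $\log n$. On $\mathcal E$, the numbers
\[
\nu_i=\xi(J_i)-n\Omega_i,\qquad N_l=\xi(J'_l)
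\]
are at most $2\sD$ in absolute value. We fix them in this range, and we fix the positions $s=(s_a)$ of the $|N|=\sum_lN_l$ exterior particles. All estimates below are uniform in these data.

\subsection{One cut with excess charge}
Let $Z_i(\nu)$ be the integral \eqref{Z} with $m=n\mu_i$, the weight restricted to $J_i$, and $n_i=n\Omega_i+\nu$ particles. Put $\hat\mu=\mu_i/\Omega_i$. Then
\[
Z_i(\nu)=Z\big(n_i\hat\mu,\,e^{\beta\nu U^{\hat\mu}}w\one_{J_i}\big)\exp\Big(\frac\beta2(\nu^2-2\nu n_i)\int U^{\hat\mu}d\hat\mu\Big).
\]
The gas on the right has the form \eqref{DZ}, with $n_i$ in place of $n$, $\zeta/\Omega_i$ in place of $\zeta$, and $W+\beta\nu(U^{\hat\mu}+\zeta/\Omega_i)$ in place of $W$. The function $U^{\hat\mu}+\zeta/\Omega_i$ is analytic on $J_i$ by \eqref{EL}, so Proposition \ref{unif} applies.

By \eqref{cheb}, $2B(f,U^{\hat\mu})=\int f\,d(\mathfrak a_i-\hat\mu)$, where $B$ now refers to $I_i$. Using this for $f=u$ and for $f=U^{\hat\mu}$, we obtain
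\begin{multline}\label{Zi}
\log Z_i(\nu)=\Xi_\beta n\Omega_i+n\int u\,d\mu_i+C_3^{(i)}\log n+C_4^{(i)}\\
+\nu\Big(\Xi_\beta+\frac\beta2-1+\int u\,d\mathfrak a_i\Big)+\frac\beta2\nu^2\log\frac{|I_i|}4+O(n^{-c}).
\end{multline}

Let $\E_0$ denote the expectation under the product of the laws defined by the $Z_i(\nu_i)$. Let $T_{i,k}$ be the Chebyshev polynomials of $I_i$, and let $u_{i,k}$ be the corresponding coefficients of $u$. With $\eta_i=\xi|_{J_i}-n\mu_i$, define
\[
Y_{i,k}=\sqrt{\frac{2\beta}k}\Big(\int T_{i,k}\,d\eta_i-\frac{ku_{i,k}}{2\beta}\Big),\qquad k\ge1.
\]
Fix a small $\delta>0$, and take the $J_i$ so small that $|T_{i,k}|\le Ce^{\delta k/2}$ in a complex neighbourhood of $J_i$. Adding a combination of the $T_{i,k}$ to $W$ in \eqref{Zi} gives
\begin{equation}\label{laplace}
\log\E_0\,e^{\langle\lambda,Y\rangle}=\tfrac12|\lambda|^2+O(n^{-c})\qquad\text{whenever }\lambda_{i,k}\prec e^{-\delta k}.
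\end{equation}

\subsection{The interaction between the cuts}
The contribution of the data $(\nu,s)$ to \eqref{DZ} is $\Pi(s)^\beta\prod_aw(s_a)\prod_iZ_i(\nu_i)\,\E_0e^{\mathcal Q}$, where
\[
\mathcal Q=\beta\sum_{i<i'}\iint\log|x-y|\,d\eta_i(x)\,d\eta_{i'}(y)+\beta\sum_{i,a}\int\log|x-s_a|\,d\eta_i(x).
\]
Expanding the logarithms in Chebyshev polynomials, we write
\[
\mathcal Q=\tfrac12\langle Y,\bA Y\rangle+\langle\bb,Y\rangle+b_0.
\]
The symmetric matrix $\bA$ depends only on the cuts, while $\bb$ and $b_0$ depend on $(\nu,s)$ but not otherwise on $n$. For some $\delta_0>0$ that does not depend on $\delta$, the entries of $\bA$ are $O(e^{-\delta_0(k+k')})$ and those of $\bb$ are $O_\prec(e^{-\delta_0k})$. We take $\delta<\delta_0/10$.

The number $|Y|^2-\langle Y,\bA Y\rangle$ is $\beta$ times the logarithmic energy of the signed measure on $\supp\mu$ that has zero mass on each cut and Chebyshev moments $\sqrt{k/2\beta}\,Y_{i,k}$. This energy is positive for $Y\neq0$, and $\bA$ is compact. So the spectrum of $\bA$ lies strictly below $1$.

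\begin{lemma}\label{glue}
Let $\mathcal G=\det(1-\bA)^{-1/2}\exp\big(b_0+\frac12\langle\bb,(1-\bA)^{-1}\bb\rangle\big)$. Then
\[
\E_0e^{\mathcal Q}\ge(1-o(1))\,\mathcal G,\qquad\E_0[e^{\mathcal Q}\one_{\mathcal E}]\le(1+o(1))\,\mathcal G.
\]
\end{lemma}

\begin{proof}
Put $Y^*=(1-\bA)^{-1}\bb$ and $Y'=Y-Y^*$. Since $Y^*=\bb+\bA Y^*$, we have $Y^*_{i,k}\prec e^{-\delta_0k}$. Moreover
\[
\mathcal Q=b_0-\tfrac12\langle Y^*,\bA Y^*\rangle+\langle Y^*,Y\rangle+\tfrac12\langle Y',\bA Y'\rangle.
\]
Let $\E_*$ be $\E_0$ tilted by $e^{\langle Y^*,Y\rangle}$. By \eqref{laplace}, it suffices to compare the $\E_*$-mean of $e^{\frac12\langle Y',\bA Y'\rangle}$ with $\det(1-\bA)^{-1/2}$.

Under $\E_*$, the vector $Y'$ again satisfies \eqref{laplace}. So its coordinates converge in law to independent standard normal variables, and $\E_*(Y'_{i,k})^2\le Ce^{2\delta k}$. Hence $\langle Y',\bA Y'\rangle$ converges in law to the corresponding Gaussian quadratic form. Fatou's lemma gives the lower bound.

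For the upper bound we prove uniform integrability on $\mathcal E$. Let $\bA'$ be $1+\delta'$ times the positive part of $\bA$, with $\delta'>0$ so small that $\bA'<1$. Then $e^{\frac12\langle Y',\bA'Y'\rangle}$ is the mean of $e^{\langle\lambda,Y'\rangle}$ over a centred Gaussian vector $\lambda$ with covariance $\bA'$. The variance of $\lambda_{i,k}$ is at most $C$ times the square root of the corresponding diagonal entry of $\bA^2$, and so is $O(e^{-\delta_0k})$.

Let $L$ be a large power of $\log n$, and consider the set where $|\lambda_{i,k}|\le Le^{-\delta_0k/4}$ for all $i,k$. By \eqref{laplace}, this set contributes at most $2\det(1-\bA')^{-1/2}$ to $\E_*e^{\frac12\langle Y',\bA'Y'\rangle}$. Its complement has probability at most $e^{-cL^2}$. On $\mathcal E$ we have $Y'_{i,k}\prec e^{\delta k}$, and hence $\langle Y',\bA'Y'\rangle\prec1$. By the Cauchy-Schwarz inequality, the complement contributes $o(1)$ on $\mathcal E$ if $L$ is large enough. So $e^{\frac12\langle Y',\bA Y'\rangle}\one_{\mathcal E}$ is bounded in $L^{1+\delta'}$, and the upper bound follows.
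\end{proof}

\subsection{Summation}
Define
\[
S(\nu,s)=\sum_i\Big(\nu_i\int u_\circ\,d\mathfrak a_i+\frac\beta2\nu_i^2\log\frac{|I_i|}4\Big)+b_0+\frac12\langle\bb,(1-\bA)^{-1}\bb\rangle.
\]
This is a polynomial of degree two in $\nu$. Its quadratic part is the maximum of $\frac\beta2\int U^\eta d\eta$ over signed measures $\eta$ on $\supp\mu$ with $\eta(I_i)=\nu_i$. It is therefore negative definite on $\{\sum_i\nu_i=0\}$.

We have $\sum_i\nu_i=-|N|$. So \eqref{Zi} and Lemma \ref{glue} give
\begin{multline*}
D_n=(1+o(1))\,\frac{\exp\big(C_1n^2+(\frac\beta2-1)n\log n+C_2n+\sum_i(C_3^{(i)}\log n+C_4^{(i)})\big)}{\det(1-\bA)^{1/2}}\\
\times\sum_N\frac{\big(n^{1-\beta/2}e^{1-\beta/2-\Xi_\beta}\big)^{|N|}}{\prod_lN_l!}\int\Pi(s)^\beta\prod_aw(s_a)\sum_\nu e^{S(\nu,s)}\,ds.
\end{multline*}
Here $N_l$ of the variables $s_a$ run over $J_l'$, and the sums are restricted to $N_l,|\nu_i|\le2\sD$.

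Rescale the particles near $y_l$ by $n^{-1/o_l}$. For fixed $N$, dominated convergence shows that the corresponding term is
\[
n^{\sum_le_l(N_l)}\Big(G_N\sum_\nu e^{S(\nu,N)}+o(1)\Big).
\]
In this expression $S(\nu,N)$ is the value of $S$ when $N_l$ particles sit at $y_l$, the sum over $\nu$ is no longer truncated, and
\[
G_N=\prod_{l<l'}|y_l-y_{l'}|^{\beta N_lN_{l'}}\prod_l\frac{\big(e^{W(y_l)+1-\beta/2-\Xi_\beta}\omega(y_l)\big)^{N_l}}{N_l!}\int\Pi(t)^\beta e^{-\beta\zeta_l\sum_a|t_a|^{o_l}}dt.
\]
The last integral is over $\R^{N_l}$, or over $[0,\infty)^{N_l}$ if $y_l$ is an endpoint of $\cI$.

The same rescaling bounds every term by
\[
n^{\sum_le_l(N_l)}\exp\big(C(1+|N|^2)\log(2+|N|)\big).
\]
We have $e_l(N_l)\le C-cN_l^2$, and $\log(2+|N|)=O(\log\log n)$. So only the finite set $\mathcal M$ of maximizers of $\sum_le_l(N_l)$ contributes. This proves Theorem \ref{thm2}, with
\begin{equation}\label{Theta}
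\Theta(z)=\det(1-\bA)^{-1/2}\sum_{N\in\mathcal M}G_N\sum_{\substack{\nu_i\in\Z-z_i\\ \sum_i\nu_i=-|N|}}e^{S(\nu,N)},\qquad\sum_iz_i\in\Z.
\end{equation}
\qed

\end{document}
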